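\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{qtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\dom}{\operatorname{dom}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\EE}{\operatorname{E}}
\newcommand{\rest}{\mathord{\restriction}}
\newcommand{\seq}[1]{\langle #1\rangle}

\title{Thin-tall spaces of uncountable width need not exist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A locally compact scattered space is called $\lambda$-thin-tall if its
height is $\lambda^+$ and its levels have size at most $\lambda$. We show
that (i) if $\lambda>\omega$ is regular and an inaccessible cardinal is
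turned into $\lambda^+$ by Mitchell's forcing, then no locally compact
scattered space has $\lambda^+$ non-empty levels of size at most
$\lambda$, (ii) the non-existence of $\omega_1$-thin-tall spaces is
equiconsistent with an inaccessible cardinal, (iii) in the model of (i)
every Boolean algebra of size greater than $\lambda$ has an irredundant
subset of size $\lambda^+$.
\end{abstract}

\maketitle

\section{Introduction}\label{sc:intro}

This paper deals with the old problem of whether ZFC yields a locally
compact scattered space of width $\omega_1$ and height $\omega_2$.
We prove that it does not, provided that an inaccessible cardinal is
consistent. Let us fix the terminology first.

\begin{definition}
An \emph{LCS space} is a locally compact, scattered Hausdorff space.
We write $X^{(\alpha)}$ for the $\alpha$th Cantor--Bendixson derivative
of $X$. The \emph{$\alpha$th level} $I_\alpha(X)$ is the set of isolated
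points of $X^{(\alpha)}$, and the \emph{height} of $X$ is the first
$\alpha$ with $I_\alpha(X)=\emptyset$. An LCS space is
\emph{$\lambda$-thin-tall} if its height is $\lambda^+$ and all its
levels have size at most $\lambda$.
\end{definition}

By Stone duality, one may equally speak of $\lambda$-thin-tall superatomic
Boolean algebras.

Rajagopalan \cite{Ra} and Juh\'asz and Weiss \cite{JW} built
$\omega$-thin-tall spaces in ZFC. Koepke and Mart\'{\i}nez \cite{KM}
obtained $\lambda$-thin-tall spaces from morasses, so in $L$ they exist
for all regular $\lambda$. Whether there is a ZFC example for
$\lambda=\omega_1$ has, to our knowledge, remained open; see the survey
\cite{Ba}. The nearest positive result is due to Juh\'asz, Shelah, Soukup
and Szentmikl\'ossy \cite{tall}: in ZFC there is an LCS space of height
$\omega_2$ with $\omega_1$ isolated points. On the negative side, Just
\cite{Ju} showed that after adding Cohen reals to a model of CH there is
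no LCS space of height $\omega_2$ with \emph{countable} levels. By
\cite{cohen}, no LCS space in such a model has $\omega_2$ non-empty
countable levels. Baumgartner and Shelah \cite{BS} showed that in
Mitchell's model a level of size $\omega_2$ cannot sit directly on top
of an initial segment of $\omega_1$ levels of size $\omega_1$.

In section \ref{sc:principle} we formulate a principle $\EE(\lambda)$
and prove that it excludes $\lambda$-thin-tall spaces (theorem
\ref{tm:levels}). The idea is taken from Juh\'asz, Nagy, Soukup and
Szentmikl\'ossy \cite[section 5]{JNSS}: one replaces open sets by their
traces on a small dense set, and uses the homogeneity of Cohen extensions
to spread a single empty intersection over a large rectangle of indices.
We also give two short applications to Boolean algebras and compact
spaces.

In \cite{JNSS} the dense set is countable, so each trace is added by one
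Cohen real. Section \ref{sc:mitchell} contains the new step, which allows
uncountable dense sets. A subset of $\lambda$ in Mitchell's extension
either is added by one Cohen real over a given intermediate model, or
behaves generically on some countable set (theorem \ref{tm:dichotomy}).

Finally, in section \ref{sc:model} we deduce that $\EE(\lambda)$ holds in
Mitchell's extension, and we determine the consistency strength of the
non-existence of $\omega_1$-thin-tall spaces (corollary \ref{cor:equi}).

Our forcing notation follows \cite{Ku}. Inaccessible means strongly
inaccessible.

\section{An intersection principle for sets of size $\lambda$}
\label{sc:principle}

The principle $\operatorname{C}(\kappa)$, introduced in \cite{JSS} and
applied in \cite{JNSS}, concerns $\kappa\times\omega$ matrices of subsets
of $\omega$. It says that certain intersections are either all non-empty
on a set of $\kappa$ indices, or all empty on a rectangle with sides of
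size $\kappa$. The following relative of it speaks about $\lambda^+$
subsets of a set of size $\lambda$.

If $a$ is a subset of a given set $D$, put $a^1=a$ and
$a^0=D\setminus a$. A sequence $\seq{a_\xi:\xi\in S}$ of subsets of $D$
is \emph{independent} if
$\bigcap_{j<k}a_{\xi_j}^{\varepsilon_j}\ne\emptyset$ whenever
$0<k<\omega$, the $\xi_j\in S$ are distinct and $\varepsilon_j\in2$.

\begin{definition}\label{df:E}
Let $\lambda$ be an infinite cardinal. Principle $\EE(\lambda)$ is the
following statement. If $0<|D|\le\lambda$ and
$\seq{a_\xi:\xi<\lambda^+}$ is a sequence of subsets of $D$, then there
are $S\in[\lambda^+]^{\lambda^+}$ and a topology on $S$ with a countable
base such that
\begin{enumerate}
\item[(a)] the non-empty open subsets of $S$ have size $\lambda^+$, and
the nowhere dense ones have size at most $\lambda$;
\item[(b)] if $\xi_0,\dots,\xi_{k-1}\in S$ are distinct and
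$\bigcap_{j<k}a_{\xi_j}^{\varepsilon_j}=\emptyset$, then there are open
sets $O_j\ni\xi_j$ such that
$\bigcap_{j<k}a_{\eta_j}^{\varepsilon_j}=\emptyset$ for every choice of
$\eta_j\in O_j$.
\end{enumerate}
\end{definition}

No separation axiom is required of $S$. In particular, if $|S|=\lambda^+$
and $\seq{a_\xi:\xi\in S}$ is independent, then the indiscrete topology on
$S$ satisfies (a) and (b).

\begin{theorem}\label{tm:levels}
If $\EE(\lambda)$ holds, then every LCS space has at most $\lambda$
non-empty levels of size $\le\lambda$. In particular, there is no
$\lambda$-thin-tall space.
\end{theorem}

\begin{proof}
Suppose that $X$ is an LCS space and $\seq{\alpha_\xi:\xi<\lambda^+}$ is
a strictly increasing sequence with $0<|I_{\alpha_\xi}(X)|\le\lambda$.
Passing to $X^{(\alpha_0)}$, we may assume that $\alpha_0=0$. So
$D=I_0(X)$ is a dense set of size at most $\lambda$.

The compact open sets form a base of $X$. Hence for each $\xi$ we can
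choose a compact open $U_\xi$ which meets $I_{\alpha_\xi}(X)$ and misses
$X^{(\alpha_\xi+1)}$. As $I_\alpha(X)$ is dense in $X^{(\alpha)}$ for
every $\alpha$,
\begin{equation}\tag{$*$}
U_\xi\cap I_{\alpha_\zeta}(X)\ne\emptyset
\quad\text{if and only if}\quad \zeta\le\xi .
\end{equation}
Apply $\EE(\lambda)$ to the traces $a_\xi=U_\xi\cap D$ to obtain a space
$S$. Let $S_0$ be a countable dense subset of $S$, and fix
$\zeta<\lambda^+$ above all elements of $S_0$. By $(*)$ and
$|I_{\alpha_\zeta}(X)|\le\lambda$, there is $x\in I_{\alpha_\zeta}(X)$
for which
$$S_1=\{\xi\in S:x\in U_\xi\}$$
has size $\lambda^+$. Also by $(*)$, $x\notin U_\xi$ for $\xi\in S_0$.
By (a) there is a non-empty open $O\subseteq S$ contained in the closure
of $S_1$.

We claim that $\seq{a_\xi:\xi\in O}$ is independent. Otherwise
$\bigcap_{j<k}a_{\xi_j}^{\varepsilon_j}=\emptyset$ for some distinct
$\xi_j\in O$. Take the sets $O_j$ given by (b), and pick
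$\eta_j\in O_j\cap O\cap S_{\varepsilon_j}$. The set
$\bigcap_{j<k}U_{\eta_j}^{\varepsilon_j}$, with complements taken in $X$,
is open and contains $x$, so it meets $D$. This means that
$\bigcap_{j<k}a_{\eta_j}^{\varepsilon_j}\ne\emptyset$, contrary to the
choice of the $O_j$.

Since $O$ is infinite, it contains distinct elements
$\xi,\xi_0,\xi_1,\dots$. The characteristic functions of the sets
$U_{\xi_n}$ define a continuous map from $U_\xi$ into the Cantor set. Its
range is compact, and it is dense by the claim, so the map is onto. But a
continuous Hausdorff image of a compact scattered space is scattered.
This is a contradiction.
\end{proof}

\begin{remark}
It follows that $\EE(\omega)$ is false. The example of \cite{tall} shows
that a bound on the bottom level alone would not suffice in the second
assertion of the theorem.
\end{remark}

Recall that a subset of a Boolean algebra is \emph{irredundant} if none of
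its elements lies in the subalgebra generated by the others.
Todor\v{c}evi\'c \cite{To} proved from PFA that uncountable Boolean
algebras have uncountable irredundant subsets, and Szentmikl\'ossy
\cite{Sz} proved from $\mathrm{MA}_{\omega_1}$ that there are no compact
S-spaces. Our principle gives statements of the same kind at $\lambda^+$.

\begin{theorem}\label{tm:boole}
Assume $\EE(\lambda)$.
\begin{enumerate}
\item Every Boolean algebra $B$ with $|B|>\lambda$ has an irredundant
subset of size $\lambda^+$.
\item If $X$ is a 0-dimensional compact Hausdorff space of density at most
$\lambda$ and hereditary Lindel\"of degree greater than $\lambda$, then
$X$ has a discrete subspace of size $\lambda^+$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By a theorem of McKenzie \cite[4.23]{Ko}, a maximal irredundant subset
of $B$ generates a dense subalgebra. So we may assume that $B$ has a dense
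subalgebra of size at most $\lambda$. Choosing an ultrafilter through each
of its non-zero elements, we represent $B$ as an algebra of subsets of a
set $D$ with $|D|\le\lambda$. Apply $\EE(\lambda)$ to a one-to-one
sequence $\seq{a_\xi:\xi<\lambda^+}$ in $B$.

Suppose that $a_{\xi_0}=\sigma(a_{\xi_1},\dots,a_{\xi_{k-1}})$ for a
Boolean term $\sigma$ and distinct $\xi_j\in S$. This equation says that
$\bigcap_{j<k}a_{\xi_j}^{\varepsilon_j}=\emptyset$ whenever
$\varepsilon_0\ne\sigma(\varepsilon_1,\dots,\varepsilon_{k-1})$. By
finitely many applications of (b), it remains true when $\xi_0$ is
replaced by any $\eta$ from some neighborhood of $\xi_0$. Then
$a_\eta=a_{\xi_0}$ for $\lambda^+$ many $\eta$, which is impossible. So
$\{a_\xi:\xi\in S\}$ is irredundant.

(2) There are clopen sets $U_\xi$, $\xi<\lambda^+$, none of which is
covered by the earlier ones. Apply $\EE(\lambda)$ to their traces on a
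dense set of size at most $\lambda$. If
$U_\xi\subseteq\bigcup_{\zeta\in F}U_\zeta$ for some $\xi\in S$ and finite
$F\subseteq S\setminus\{\xi\}$, then by (a), (b) and density the same
inclusion holds with $\xi$ replaced by an index above $F$. This is
impossible. By compactness we can therefore choose
$x_\xi\in U_\xi\setminus\bigcup\{U_\zeta:\zeta\in S\setminus\{\xi\}\}$
for each $\xi\in S$. These points form a discrete subspace.
\end{proof}

\section{A dichotomy for Mitchell's forcing}\label{sc:mitchell}

From now on $\lambda$ is an uncountable regular cardinal and
$\kappa>\lambda$ is inaccessible. We recall the forcing of Mitchell
\cite{Mi}, in a form close to that of Abraham \cite{Ab}.

Let $C(A)$ be the poset of finite partial functions from $A$ to $2$, and
let $\Lambda$ be the set of non-zero limit ordinals below $\kappa$. Suppose
that $\alpha\in\Lambda\cup\{0\}$, $\delta\in\Lambda\cup\{\kappa\}$ and
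$\alpha<\delta$. Let $R(\alpha,\delta)$ consist of the functions $q$ on
$\Lambda\cap(\alpha,\delta]$ such that
\begin{enumerate}
\item[(i)] $q(\beta)$ is a nice $C([\alpha,\beta))$-name for a subset of
$\lambda\times\beta$, and it is forced to be a function of size
$<\lambda$;
\item[(ii)] the \emph{support} of $q$, that is, the set of $\beta$ for
which $q(\beta)$ is not the empty name, has size $<\lambda$.
\end{enumerate}
By the c.c.c.\ and the regularity of $\lambda$, the names in (i) have size
$<\lambda$. Names that we define will be tacitly replaced by nice ones.

Put $M(\alpha,\delta)=C([\alpha,\delta))\times R(\alpha,\delta)$, and let
$(p',q')\le(p,q)$ if $p'\supseteq p$ and
$$p'\rest\beta\Vdash q'(\beta)\supseteq q(\beta)
\quad\text{for all }\beta\in\Lambda\cap(\alpha,\delta].$$
We write $q'\le_0q$ if $(\emptyset,q')\le(\emptyset,q)$.

\begin{lemma}\label{lm:mix}
\begin{enumerate}
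\item Every $\le_0$-decreasing sequence of length $<\lambda$ has a
$\le_0$-lower bound.
\item Let $n<\omega$ and $(p_i,q_i)\le(\emptyset,q)$ for $i<n$. If the
restrictions $p_i\rest(\alpha+\omega)$ are pairwise incompatible, then
there is $q'\le_0q$ such that $(p_i,q')\le(p_i,q_i)$ for all $i<n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) take a name for the union at each coordinate. For (2) let
$q'(\beta)$ be a name which equals $q_i(\beta)$ if $p_i\rest\beta$ is in
the generic filter, and equals $q(\beta)$ if there is no such $i$. These
cases exclude each other because $\beta\ge\alpha+\omega$. In each case
$q'(\beta)$ includes $q(\beta)$, and the support of $q'$ is contained in
the union of the supports of $q$ and the $q_i$.
\end{proof}

Let $G$ be $M(0,\kappa)$-generic over $V$, and let $c:\kappa\to2$ be the
union of the first coordinates of its elements. For $\alpha\in\Lambda$ let
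$G_\alpha$ be the restriction of $G$ to $M(0,\alpha)$, and put
$W_\alpha=V[G_\alpha]$. These models increase with $\alpha$. The next
proposition collects standard facts from \cite{Mi} and \cite{Ab}. We
recall why they hold for our presentation of the poset.

\begin{proposition}\label{pr:standard}
Let $\alpha\in\Lambda$.
\begin{enumerate}
\item Every sequence of ordinals of length $<\lambda$ in $W_\alpha$ belongs
to $V[c\rest\alpha]$.
\item In $V[G]$ the cardinals and cofinalities $\le\lambda$ are preserved
and $\kappa=\lambda^+$.
\item $\kappa$ is inaccessible in $W_\alpha$, and every subset of $\lambda$
in $V[G]$ belongs to $W_\gamma$ for some $\gamma\in\Lambda$.
\item $V[G]=W_\alpha[H]$, where $H$ is generic over $W_\alpha$ for the
poset $M(\alpha,\kappa)$ of $W_\alpha$, and the union of the first
coordinates of $H$ is $c\rest[\alpha,\kappa)$. In particular,
$c\rest[\alpha,\kappa)$ is $C([\alpha,\kappa))$-generic over $W_\alpha$.
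\end{enumerate}
\end{proposition}

\begin{proof}
By lemma \ref{lm:mix}(2) with $n=1$, the identity is a projection from the
product of the posets $C(\delta)$ and $\seq{R(0,\delta),\le_0}$ onto
$M(0,\delta)$. The first factor is c.c.c.\ and the second is
$\lambda$-closed. By Easton's lemma, every sequence of ordinals of length
$<\lambda$ in the product extension is added by the first factor. This
gives (1) and the preservation of cardinals and cofinalities
$\le\lambda$.

We have $|M(0,\alpha)|<\kappa$. A $\Delta$-system argument on the supports
now shows that $M(0,\kappa)$ is $\kappa$-c.c., and (3) follows. By density,
coordinate $\beta$ adds a map from a subset of $\lambda$ onto $\beta$.
Hence $\kappa$ becomes $\lambda^+$.

For (4), note that by (1) the poset $M(\alpha,\kappa)$ is the same in
$W_\alpha$ and in $V[c\rest\alpha]$. For $\beta>\alpha$, a $C(\beta)$-name
can be read as a $C(\alpha)$-name for a $C([\alpha,\beta))$-name, and
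conversely. Thus cutting conditions at $\alpha$ defines a map from
$M(0,\kappa)$ into $M(0,\alpha)*\dot M(\alpha,\kappa)$ which preserves and
reflects the order. Its range is dense. Indeed, given
$(b,(\dot p,\dot q))$, extend $b$ to decide $\dot p$ and to force that
$\dot q$ equals a certain $C(\alpha)$-name for an element of
$R(\alpha,\kappa)$. By the c.c.c., the support of this element is covered
by a set of size $<\lambda$ in $V$. Reading its coordinates as
$C(\beta)$-names, we get the required condition of $M(0,\kappa)$.
\end{proof}

\begin{definition}\label{df:tame}
Let $\alpha\in\Lambda$ and let $a\subseteq\lambda$ be in $V[G]$.

{\bf (1)} The set $a$ is \emph{tame over $\alpha$} if
$a\in W_\alpha[c\rest A]$ for some $A\subseteq[\alpha,\kappa)$ which
belongs to $W_\alpha$ and is countable there.

{\bf (2)} The set $a$ is \emph{wild over $\alpha$} if $W_\alpha$ contains a
sequence $\seq{t_n,r_{n,0},r_{n,1}:n<\omega}$ such that $t_n\in\lambda$,
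$r_{n,i}\in C([\alpha,\kappa))$, the sets
$\dom(r_{n,0})\cup\dom(r_{n,1})$ are pairwise disjoint, and
$$r_{n,i}\subseteq c\quad\text{implies}\quad t_n\in a^i
\qquad(n<\omega,\ i<2).$$
\end{definition}

\begin{theorem}\label{tm:dichotomy}
For each $\alpha\in\Lambda$, every subset of $\lambda$ in $V[G]$ is tame or
wild over $\alpha$.
\end{theorem}

In the proof a Cohen coordinate is used to choose between two conflicting
conditions. This device comes from Mitchell's proof \cite{Mi} that his
forcing adds no new branches to trees.

\begin{proof}[Proof of theorem \ref{tm:dichotomy}]
By proposition \ref{pr:standard}(4) we may work in $W_\alpha$ and force with
$M(\alpha,\kappa)$. Lemma \ref{lm:mix} holds in this model as well. Fix a
name $\dot a$ for a subset of $\lambda$ and a condition
$(\bar p,\bar q)$. It suffices to find an extension of this condition which
forces $\dot a$ to be tame or forces it to be wild.

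Let $F\subseteq[\alpha,\kappa)$ be finite. Say that $(p,q)$ \emph{splits
outside $F$} if there are $t<\lambda$, $q'\le_0q$ and
$r_0,r_1\in C([\alpha,\kappa))$, with domains disjoint from
$F\cup\dom(p)$, such that
$$(p\cup r_i,q')\Vdash t\in\dot a^i\qquad\text{for }i<2.$$
If $(p,q)$ does not split outside $F$, then this remains so when $q$ is
replaced by a $\le_0$-extension.

\medskip
\noindent{\bf Case 1.} \emph{There are $p\supseteq\bar p$ and
$q\le_0\bar q$ such that $(p,q')$ splits outside $F$ for all $q'\le_0q$ and
all finite $F$.}

\smallskip
Put $q_0=q$. By induction choose $q_{n+1}\le_0q_n$, $t_n$, $r_{n,0}$ and
$r_{n,1}$ witnessing that $(p,q_n)$ splits outside
$\bigcup\{\dom(r_{m,i}):m<n,\ i<2\}$. Let $q^*$ be a $\le_0$-lower bound of
the $q_n$. If the generic filter contains $(p,q^*)$ and
$r_{n,i}\subseteq c$, then it contains $(p\cup r_{n,i},q_{n+1})$, which
forces $t_n\in\dot a^i$. So $(p,q^*)$ forces that $\dot a$ is wild.

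\medskip
\noindent{\bf Case 2.} \emph{For all $p\supseteq\bar p$ and $q\le_0\bar q$
there are $q'\le_0q$ and a finite $F$ such that $(p,q')$ does not split
outside $F$.}

\smallskip
We first find a countable $A\supseteq\dom(\bar p)$ and $q^*\le_0\bar q$
with the following property:
\begin{enumerate}
\item[$(\dagger)$] for every $u\in C(A)$ extending $\bar p$ there is a
finite $F_u\subseteq A$ such that $(u,q^*)$ does not split outside $F_u$.
\end{enumerate}
Start with $A_0=\dom(\bar p)$ and $q_0=\bar q$. Given $A_n$ and $q_n$,
apply the case assumption successively to the countably many $u\in C(A_n)$
extending $\bar p$, each time $\le_0$-extending the second coordinate. Let
$q_{n+1}$ be a lower bound of the resulting sequence, and obtain $A_{n+1}$
by adding to $A_n$ the finite sets used. Then $A=\bigcup_nA_n$ and a lower
bound $q^*$ of the $q_n$ satisfy $(\dagger)$.

\medskip
\noindent{\bf Claim.} \emph{If $t<\lambda$ and, for $i<2$, the condition
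$(s_i,w_i)\le(\bar p,q^*)$ forces $t\in\dot a^i$, then $s_0\rest A$ and
$s_1\rest A$ are incompatible.}

\smallskip
Otherwise, extending $s_0$ and $s_1$, we may assume that
$s_0\rest A=s_1\rest A=u$. Choose $e\in[\alpha,\alpha+\omega)$ outside the
finite set $F_u\cup\dom(s_0)\cup\dom(s_1)$, and put
$$r_i=(s_i\setminus u)\cup\{\seq{e,i}\}.$$
The domain of $r_i$ is disjoint from $F_u\cup\dom(u)$. The functions
$u\cup r_0$ and $u\cup r_1$ disagree at $e$, so lemma \ref{lm:mix}(2) gives
$q'\le_0q^*$ with
$$(u\cup r_i,q')\le(u\cup r_i,w_i)\le(s_i,w_i)\qquad\text{for }i<2.$$
Thus $(u,q^*)$ splits outside $F_u$. This contradicts $(\dagger)$ and
proves the claim.

\smallskip
Suppose now that the generic filter contains $(\bar p,q^*)$, and let $a$ be
the value of $\dot a$. Then
$$a=\{t<\lambda:\text{some }(s,w)\le(\bar p,q^*)\text{ with }
s\rest A\subseteq c\text{ forces }t\in\dot a\}.$$
Indeed, if $t\in a$, then a condition in the filter puts $t$ into the right
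hand side. If $t\notin a$, then a condition in the filter below
$(\bar p,q^*)$ forces $t\in\dot a^0$, and the claim keeps $t$ out of the
right hand side. Hence $a\in W_\alpha[c\rest A]$, so $(\bar p,q^*)$ forces
that $\dot a$ is tame.
\end{proof}

\section{Models without $\lambda$-thin-tall spaces}\label{sc:model}

We keep the notation of the previous section. Many tame sets will be
handled by isomorphic Cohen names, as in \cite{JSS}, while many wild sets
will yield an independent sequence.

\begin{theorem}\label{tm:E}
$\EE(\lambda)$ holds in $V[G]$.
\end{theorem}

\begin{proof}
We work in $V[G]$, where $\kappa=\lambda^+$. Let $\seq{a_\xi:\xi<\kappa}$
be a sequence of subsets of $D$, where $0<|D|\le\lambda$. Taking preimages
under a map from $\lambda$ onto $D$, we may assume that $D=\lambda$. The
set
$$\Sigma=\{\nu<\kappa:\cf(\nu)>\omega\}\subseteq\Lambda$$
is stationary in $\kappa$. In each of the two cases below we pass to a
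subsequence, index it by $\Sigma$, and find $S\subseteq\Sigma$ as in
definition \ref{df:E}. This is enough, since (a) and (b) do not refer to
the order of the indices.

\medskip
\noindent{\bf Case 1.} \emph{For every $\alpha\in\Lambda$, the set $a_\xi$
is tame over $\alpha$ for fewer than $\kappa$ indices $\xi$.}

\smallskip
Using theorem \ref{tm:dichotomy}, choose recursively distinct indices
$\xi_\nu$, $\nu\in\Sigma$, such that $b_\nu=a_{\xi_\nu}$ is wild over
$\nu$. Let $\seq{t^\nu_n,r^\nu_{n,0},r^\nu_{n,1}:n<\omega}\in W_\nu$
witness this.

By proposition \ref{pr:standard}(1), $\seq{t^\nu_n:n<\omega}$ belongs to
$V[c\rest\nu]$. By the c.c.c.\ and $\cf(\nu)>\omega$, it belongs to
$V[c\rest\gamma]$ for some $\gamma<\nu$. By Fodor's lemma one $\gamma$
works for $\kappa$ many $\nu$. The model $V[c\rest\gamma]$ contains fewer
than $\kappa$ functions from $\omega$ to $\lambda$. So there is
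$S\in[\Sigma]^\kappa$ on which $t^\nu_n=t_n$ does not depend on $\nu$.
Thinning out $S$, we may also assume that
$\dom(r^\nu_{n,i})\subseteq\nu'$ whenever $\nu<\nu'$ are in $S$.

We show that $\seq{b_\nu:\nu\in S}$ is independent. Let
$\nu_0<\dots<\nu_{k-1}$ be in $S$ and let
$\varepsilon_0,\dots,\varepsilon_{k-1}\in2$. Put $N_0=\omega$ and
$$N_{j+1}=\{n\in N_j:r^{\nu_j}_{n,\varepsilon_j}\subseteq c\}
\qquad(j<k).$$
For $j<k$, the set $N_j$ is defined from $c\rest\nu_j$ and the witnesses
for $\nu_0,\dots,\nu_{j-1}$, so it lies in $W_{\nu_j}$. The sequence of
conditions $r^{\nu_j}_{n,\varepsilon_j}$, $n\in N_j$, also lies in
$W_{\nu_j}$, and their domains are pairwise disjoint. As
$c\rest[\nu_j,\kappa)$ is generic over $W_{\nu_j}$, the set $N_{j+1}$ is
infinite whenever $N_j$ is. Hence there is $n\in N_k$, and then
$t_n\in\bigcap_{j<k}b_{\nu_j}^{\varepsilon_j}$.

Thus $S$ with the indiscrete topology is as required.

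\medskip
\noindent{\bf Case 2.} \emph{For some $\alpha\in\Lambda$, the set $a_\xi$
is tame over $\alpha$ for $\kappa$ many indices $\xi$.}

\smallskip
Enumerate these indices without repetition as $\xi_\nu$, $\nu\in\Sigma$.
Put $b_\nu=a_{\xi_\nu}$, and let $A_\nu\in W_\alpha$ witness that $b_\nu$
is tame. The set $A_\nu\cap\nu$ is bounded in $\nu$. By Fodor's lemma there
are $\gamma\in\Lambda\setminus\alpha$ and
$S\in[\Sigma\setminus\gamma]^\kappa$ such that
$A_\nu\cap\nu\subseteq\gamma$ for all $\nu\in S$. Let
$$B_\nu=(A_\nu\setminus\nu)\cup[\nu,\nu+\omega).$$
Thinning out $S$, we may assume that these sets are pairwise disjoint.
For $\nu\in S$ choose a bijection $e_\nu:\omega\to B_\nu$ in $W_\gamma$,
and put $c_\nu=c\circ e_\nu$. Then $b_\nu\in W_\gamma[c_\nu]$, and by
proposition \ref{pr:standard}(4)
\begin{enumerate}
\item[(i)] $c_\nu$ is $C(\omega)$-generic over $W_\nu$;
\item[(ii)] $\seq{c_{\nu_j}:j<k}$ is $C(\omega)^k$-generic over $W_\gamma$
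whenever the $\nu_j\in S$ are distinct.
\end{enumerate}
In $W_\gamma$ there are fewer than $\kappa$ nice $C(\omega)$-names for
subsets of $\lambda$. So we may assume that there is a single name
$\tau\in W_\gamma$ with $b_\nu=\tau[c_\nu]$ for all $\nu\in S$.

For $u\in C(\omega)$ let $O_u=\{\nu\in S:u\subseteq c_\nu\}$. Remove from
$S$ those of the countably many sets $O_u$ which have size $<\kappa$. After
this, $S$ still has size $\kappa$, and every $O_u$ is empty or of size
$\kappa$. Give $S$ the topology with base $\{O_u:u\in C(\omega)\}$.

To finish the proof of (a), let $N\subseteq S$ be nowhere dense. Then
$$Z=\{u\in C(\omega):O_u\cap N=\emptyset\}$$
is dense in $C(\omega)$. By proposition \ref{pr:standard}(3),
$Z\in W_\delta$ for some $\delta\in\Lambda$. If $\nu\in S\setminus\delta$,
then by (i) there is $u\in Z$ with $u\subseteq c_\nu$, so $\nu\notin N$.
Therefore $N\subseteq\delta$ and $|N|\le\lambda$.

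To prove (b), let $\nu_0,\dots,\nu_{k-1}\in S$ be distinct with
$\bigcap_{j<k}b_{\nu_j}^{\varepsilon_j}=\emptyset$. Write $\tau_j$ for the
copy of $\tau$ on the $j$th factor of $C(\omega)^k$. By (ii) there are
finite $u_j\subseteq c_{\nu_j}$ such that, in $W_\gamma$,
\begin{equation}\tag{$**$}
\seq{u_j:j<k}\Vdash\bigcap_{j<k}\tau_j^{\varepsilon_j}=\emptyset.
\end{equation}
Let $\eta_j\in O_{u_j}$ be arbitrary, not necessarily distinct, and suppose
that $t\in\bigcap_{j<k}b_{\eta_j}^{\varepsilon_j}$. Each $c_{\eta_j}$ is
generic over $W_\gamma$, so there is a finite $v_j$ with
$u_j\subseteq v_j\subseteq c_{\eta_j}$ which forces
$t\in\tau^{\varepsilon_j}$. Then $\seq{v_j:j<k}$ extends $\seq{u_j:j<k}$
and forces $t\in\bigcap_{j<k}\tau_j^{\varepsilon_j}$, contradicting $(**)$.
So the neighborhoods $O_{u_j}$ satisfy (b).
\end{proof}

Theorems \ref{tm:levels}, \ref{tm:boole} and \ref{tm:E} together give our
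main result.

\begin{corollary}\label{cor:main}
Let $\lambda>\omega$ be regular and let $\kappa>\lambda$ be inaccessible.
There is a generic extension, preserving cardinals and cofinalities
$\le\lambda$, in which $\kappa=\lambda^+$ and no LCS space has $\lambda^+$
non-empty levels of size $\le\lambda$. In particular, it contains no
$\lambda$-thin-tall space. Both statements of theorem \ref{tm:boole} hold
there as well.
\end{corollary}

\begin{remark}
In this model $2^\omega>\lambda$. Our argument does not decide whether CH
yields an $\omega_1$-thin-tall space, and it does not apply to singular
$\lambda$.
\end{remark}

The inaccessible cardinal cannot be dispensed with. This follows from two
known results. The first combines Jensen's construction of morasses,
relativized to $L[A]$ for $A\subseteq\omega_1$ (see \cite{De}), with
\cite{Ve}. The second is from \cite{KM}.

\begin{qtheorem}
{\rm(1)} If $\omega_2$ is not inaccessible in $L$, then there is a
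simplified $(\omega_1,1)$-morass.

{\rm(2)} If there is a simplified $(\omega_1,1)$-morass, then there is an
$\omega_1$-thin-tall space.
\end{qtheorem}

Combining this with corollary \ref{cor:main} for $\lambda=\omega_1$, we
obtain the exact answer to the problem stated in the introduction.

\begin{corollary}\label{cor:equi}
The following theories are equiconsistent:
\begin{enumerate}
\item[(i)] ZFC $+$ ``there is an inaccessible cardinal'';
\item[(ii)] ZFC $+$ ``there is no LCS space of height $\omega_2$ all of
whose levels have size at most $\omega_1$''.
\end{enumerate}
\end{corollary}

\end{document}
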